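\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Mab}{M^{\mathrm{ab}}}

\title{Zero entropy of minimizing geodesics for rank one locally symmetric spaces and counting in homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed or convex cocompact quotient of a rank one symmetric space of any dimension. We prove that the geodesics which minimize length in the maximal abelian cover of $M$ have zero topological entropy, and that at most $\exp(CT^\alpha)$ closed geodesics of length at most $T$ are shortest in their homology class, for some $\alpha<1$. In particular, every Mather measure has zero entropy. The same method gives a Birman--Series theorem for the stretch loci of maps to circles and trees, and shows that a compact invariant set of positive entropy never carries a H\"older eigenfunction of nonzero frequency.
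\end{abstract}

\section{Introduction}

\subsection{Background and results.}
Geodesics that minimize length in homology are the basic objects of Aubry--Mather theory for geodesic flows \cite{Ban,Mat}. They also govern best Lipschitz maps to the circle \cite{DU,GK}, the non-dense horospheres of cyclic covers \cite{FLM}, and the extreme cases of counting problems with homological constraints \cite{Ana,BL}. On a hyperbolic surface they are known to be scarce. The support of a minimizing measure is a geodesic lamination, so it has zero entropy and Hausdorff dimension one by the work of Birman and Series \cite{BS}. See \cite{MP} for counting results on surfaces.

In higher dimensions the support is still a lamination, but disjointness of the leaves no longer gives an evident bound on their number. Farre, Landesberg and Minsky \cite{FLM} prove their dimension estimate for quasi-minimizing rays only for surfaces, and point to the difficulty of understanding the minimizing locus in dimension three. Rudd \cite{Rud} has constructed three dimensional examples in which the relevant lamination has only closed leaves. To our knowledge it has been open, even for closed hyperbolic $3$-manifolds, whether minimizing geodesics can have positive entropy. We show that they cannot.

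Let $X$ be a rank one symmetric space of noncompact type, let $\Gamma$ be a discrete torsion free group of isometries of $X$, and put $M=\Gamma\backslash X$. Throughout the introduction we assume that
\[ \text{$M$ is closed, or more generally convex cocompact and $\Gamma$ is infinite.}\]
Let $\Omega\subset \mathrm{T}^1M$ be the compact set of vectors whose geodesics stay in the convex core; if $M$ is closed then $\Omega=\mathrm{T}^1M$. Write $\phi_t$ for the geodesic flow and $\Mab=[\Gamma,\Gamma]\backslash X$ for the maximal abelian cover. Let $Z_{\min}\subset\Omega$ be the set of vectors whose geodesics, lifted to $\Mab$, realize the distance between any two of their points. It is compact and $\phi_t$ invariant. Our main result is the following.

\begin{theorem}[Zero entropy of minimizing geodesics]\label{main}
There are constants $\alpha=\alpha(X)<1$ and $C=C(M)$ such that the following hold.
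\begin{enumerate}
\item For $T\ge1$, at most $\exp(CT^\alpha)$ closed geodesics of length at most $T$ are shortest among the closed curves in their class in $H_1(M,\Z)$.
\item The geodesic flow on $Z_{\min}$ has zero topological entropy, and $Z_{\min}$ has Hausdorff dimension at most one.
\end{enumerate}
\end{theorem}

Closed quaternionic and Cayley hyperbolic manifolds have finite first homology, so in those geometries the theorem is of interest only in infinite volume.

For a closed $1$-form $\omega$ on $M$, let $c(\omega)$ be the maximum of $\int\omega\,d\mu$ over the $\phi_t$ invariant probability measures $\mu$. When $\omega$ is not exact, the measures attaining the maximum are called the Mather measures of $\omega$. Each invariant probability measure $\mu$ has a rotation vector in $H_1(M,\R)$, given by $[\omega]\mapsto\int\omega\,d\mu$. These vectors fill a compact convex set $\mathcal B$, which for closed $M$ is the unit ball of the stable norm. Let $H(\xi)$ be the supremum of the entropies of the measures with rotation vector $\xi$. In the interior of $\mathcal B$ this function gives the growth rate of closed geodesics with prescribed asymptotic homology \cite{BL}. Anantharaman \cite{Ana} studied the corresponding counting problem at the boundary.

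\begin{corollary}\label{mather}
Every Mather measure has zero entropy. In particular $H$ vanishes on the boundary of $\mathcal B$.
\end{corollary}

We also obtain a rate of decay near the boundary, uniform in the cohomology class.

\begin{theorem}\label{near}
There is a constant $C=C(M)$ with the following property. Let $\omega$ be a closed $1$-form which is not exact, and let $0<\eta<1$. Let $N_\eta(T)$ be the number of closed geodesics $\gamma$ of length $\ell(\gamma)\le T$ with $\int_\gamma\omega\ge(1-\eta)c(\omega)\ell(\gamma)$. Then
\[ \limsup_{T\to\infty}\frac1T\log^+ N_\eta(T)\le \frac{C}{(\log (1/\eta))^{1-\alpha}}. \]
\end{theorem}

The method is not limited to homology. The next result is a Birman--Series theorem in all dimensions for maps to trees. Taking the tree to be $\R$, it applies to the laminations which Gu\'eritaud--Kassel \cite{GK} and Daskalopoulos--Uhlenbeck \cite{DU} associate to best Lipschitz maps from a closed hyperbolic manifold to the circle.

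\begin{theorem}\label{trees}
Let $\Gamma$ act by isometries on a real tree $Y$, and let $f:X\to Y$ be equivariant and $c$-Lipschitz, with $c>0$. Let $Z_f\subset\Omega$ be the set of vectors along whose lifted geodesics $f$ multiplies all distances by $c$. Then $Z_f$ has zero topological entropy and Hausdorff dimension at most one.
\end{theorem}

Finally, the length spectrum of a non-elementary $\Gamma$ is known to be non-arithmetic \cite{Ben,Dal,Kim}. By the Liv\v{s}ic theorem, this says that the flow on $\Omega$ has no H\"older eigenfunction of nonzero frequency. We extend this to every invariant set of positive entropy. Such a set need not contain a single closed orbit.

\begin{theorem}\label{eigen}
Let $Z\subset\Omega$ be a compact invariant set with positive topological entropy. If $\chi:Z\to S^1$ is H\"older continuous and $\chi\circ\phi_t=e^{i\zeta t}\chi$ for all $t$, then $\zeta=0$.
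\end{theorem}

Zero entropy theorems of a similar kind were proved, by different arguments, by Bochi and Rams \cite{BR} for certain $2\times2$ matrix cocycles and by Gao and Shen \cite{GS} for analytic expanding circle maps. Our exponent $\alpha$ is explicit but very close to one. We do not know whether polynomial bounds hold, as they do for laminations on surfaces, and we do not treat variable curvature. The analogous statement for compact invariant sets fails in rank two; see subsection \ref{sslimits}.

\subsection{Outline of the proof of Theorem \ref{main}.}
Suppose that four long segments from a given family join, approximately, each of two points $a,a'$ to each of two points $b,b'$. We call this a rectangle, and we call
\[ d(a,b)+d(a',b')-d(a,b')-d(a',b) \]
its twist. This is a finite version of the cross ratio, or temporal distance, studied by Otal \cite{Ota}. Non-vanishing of cross ratios lies behind the non-arithmeticity results just cited. For minimizing segments with matching homology, the twist is bounded by a constant times the error with which the segments meet the four points. We show that every sufficiently large family contains a rectangle whose twist is much bigger than that error.

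The first step is combinatorial. We code segments by words in $\Gamma$ and cut the words into blocks. If the number of words is nearly multiplicative in the number of blocks, then a theorem of Erd\H os \cite{Erd} provides a \emph{box}: two choices for each of $m$ consecutive blocks, with all $2^m$ combinations realized. The box replaces the local product structure that an arbitrary invariant set lacks.

The second step is algebraic. Up to a small relative error, a fixed power of $e^{d(x,y)}$ is a kernel of finite rank. If all the rectangles in a box had very small twist, this kernel would give a large matrix of small rank which is nearly triangular and has large diagonal entries. No such matrix exists. The triangular matrix device is the standard proof, familiar from stability theory, that a bilinear equation cannot define a large half graph. Rank conditions on cross ratios also appear in the work of Labourie \cite{Lab}.

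\subsection{Organization of the paper.}
Section \ref{sec2} contains the facts about $X$ that we need and defines the complexity of a family of segments. In Section \ref{sec3} we state the general result on rectangles, Theorem \ref{twist}, and show that boxes contain twisted rectangles. Section \ref{sec4} constructs boxes and finishes the proofs of Theorems \ref{twist} and \ref{main}. The remaining results are deduced in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation.}
We scale the metric of $X$ so that the maximum sectional curvature is $-1$, and fix a point $o\in X$. Write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of $o$. Until subsection \ref{ssmain}, $\Gamma$ is an arbitrary discrete torsion free group of isometries. We put
\[ |\gamma|=d(o,\gamma o),\qquad V(r)=\#\{\gamma\in\Gamma:|\gamma|\le r\}. \]
Comparing volumes shows that $V(r)$ grows at most exponentially.

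All geodesics have unit speed, and $v(t)$ denotes the geodesic with initial vector $v$. On $\mathrm{T}^1X$ we use the invariant metric
\[ d_1(v,w)=\max_{|t|\le1}d(v(t),w(t)), \]
which is locally bi-Lipschitz equivalent to the Sasaki metric. When a vector appears in an expression which calls for a point, such as $d(v,w)$, we mean its base point.

\subsection{Properties of geodesics in $X$.}
The distance between two geodesics of $X$ is a convex function of time. Write $(x|y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$ for the Gromov product. Since $X$ is Gromov hyperbolic, there is a constant $c_0$ such that, for all $x,y,z,w\in X$,
\begin{gather}
(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-c_0, \label{hyp1}\\
(x|y)_z\le d(z,[x,y])\le (x|y)_z+c_0; \label{hyp2}
\end{gather}
see \cite[Chapter III.H]{BH}. We also need the following standard estimate.

\begin{lemma}\label{pin}
For each $r>0$ there is a constant $C_r$ with the following property. Let $\ell\ge C_r$, and let $\sigma,\sigma'$ be geodesics with $d(\sigma(t),\sigma'(t))\le r$ for $t=t_0\pm\ell$. Then there is $t'$ with $|t'-t_0|\le r+1$ and
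\[ d_1(\dot\sigma(t_0),\dot\sigma'(t'))\le C_re^{-\ell}. \]
\end{lemma}

\begin{proof}
Take $t_0=0$ and $\ell$ large in terms of $r$. Hessian comparison shows that $F(t)=\sinh d(\sigma(t),\sigma'(\R))$ satisfies $F''\ge F$ in the sense of distributions. Hence $F(t)\le\sinh r\cosh t/\cosh\ell$ on $[-\ell,\ell]$.

Let $\sigma'(s(t))$ be the point of $\sigma'$ nearest to $\sigma(t)$, and suppose that $|t|\le 2r+2$. Then $d(\sigma(t),\sigma'(s(t)))=O_r(e^{-\ell})$, so $|s(t)-s(0)|=|t|+O_r(e^{-\ell})$. Convexity gives $d(\sigma(t),\sigma'(t))\le r$, so $|s(t)-t|\le r+\frac12$. For $t=\pm(2r+2)$ it follows that $s(t)-s(0)$ has the sign of $t$, and so
\[ d(\sigma(t),\sigma'(s(0)+t))=O_r(e^{-\ell}). \]
By convexity the same bound holds for $|t|\le1$. Take $t'=s(0)$.
\end{proof}

\subsection{Algebraic properties of the distance function.}
The next lemma is the only place where we use that $X$ is symmetric.

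\begin{lemma}\label{kernel}
There are $\kappa\in\{2,4\}$, an integer $D$, and a function $\Psi:X\times X\to\R$ such that every matrix $(\Psi(x_r,y_s))_{r,s}$ has rank at most $D$, and
\[ e^{\kappa d(x,y)}\le\Psi(x,y)\le e^{\kappa d(x,y)}\bigl(1+De^{-2d(x,y)}\bigr). \]
\end{lemma}

\begin{proof}
Give the Lie algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the inner product defined by the Killing form and the Cartan involution. Choose $H_0\in\mathfrak p$ so that $\exp(tH_0)o$ has unit speed. The group $\Ad K$ is orthogonal and $\operatorname{ad}H_0$ is symmetric. With our normalization the eigenvalues of $\operatorname{ad}H_0$ are the integers $j$ with $|j|\le q$, where $q=1$ for real hyperbolic spaces and $q=2$ otherwise. Let $n_j$ be their multiplicities, and set
\[ \Psi(go,ho)=n_q^{-1}\|\Ad(g^{-1}h)\|_{\mathrm{HS}}^2. \]
Since $X$ has rank one, $g^{-1}h\in K\exp(tH_0)K$ with $t=d(go,ho)$. Therefore $\Psi(go,ho)=n_q^{-1}\sum_jn_je^{2jt}$. This gives the inequalities, with $\kappa=2q$ and $D=(\dim\mathfrak g)^2$.

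Now put $Q_g=\Ad(g)\Ad(g)^{\top}$. Then $n_q\Psi(go,ho)=\operatorname{tr}(Q_g^{-1}Q_h)$. This is the value at $(Q_g^{-1},Q_h)$ of a bilinear form on the $D$ dimensional space $\operatorname{End}(\mathfrak g)$, which gives the bound on the rank.
\end{proof}

\subsection{Families of segments and their complexity.}

\begin{definition}
A family $\cS$ of geodesic segments in $X$ is \emph{$R$-admissible} if every point of every segment is within $R$ of $\Gamma o$, and $\cS$ is closed under the action of $\Gamma$, translation of the parameter, and passage to subsegments. Let $E(T)$ be the set of $\gamma\in\Gamma$ for which some segment of length $T$ in $\cS$ starts within $R$ of $o$ and ends within $R$ of $\gamma o$. The \emph{complexity} of $\cS$ is $p(T)=\max\{1,\#E(T)\}$.
\end{definition}

Cutting a segment in two, and choosing a point of $\Gamma o$ near the cut, shows that $E(S+T)\subset E(S)E(T)$. Also $|\gamma|\le T+2R$ for $\gamma\in E(T)$. Thus
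\begin{equation}\label{submult}
p(S+T)\le p(S)p(T),\qquad p(T)\le V(T+2R).
\end{equation}

\begin{lemma}\label{small}
Let $Z\subset\mathrm{T}^1M$ be compact and invariant, and suppose that all lifts of its orbit segments belong to an $R$-admissible family with $\log p(T)=o(T)$. Then $Z$ has zero topological entropy and Hausdorff dimension at most one.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$, and partition the closed ball $B(o,R)$ into $n_\varepsilon$ sets of diameter at most $\varepsilon$. Each vector of $Z$ has a lift $v$ with $v(-1)\in B(o,R)$ and $v(T+1)\in\gamma B(o,R)$ for some $\gamma\in E(T+2)$. Record $\gamma$ and the sets containing $v(-1)$ and $\gamma^{-1}v(T+1)$. By convexity, two vectors with the same record stay $\varepsilon$-close for $d_1$ during the times $[0,T]$. So $Z$ has a $(T,\varepsilon)$-spanning set with at most $n_\varepsilon^2p(T+2)$ elements, and the entropy is zero.

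Similarly, each vector of $Z$ has a lift $v$ with $v(-\ell)\in B(o,R)$ and $v(\ell)\in\gamma B(o,R)$ for some $\gamma\in E(2\ell)$. By Lemma \ref{pin}, all the lifts with a given $\gamma$ lie within $C_{2R}e^{-\ell}$ of one orbit segment of length $4R+2$. So $Z$ is covered by $O(e^\ell p(2\ell))$ balls of radius $O(e^{-\ell})$. This gives the bound on the dimension.
\end{proof}

\section{The twist of a rectangle}\label{sec3}

In this section we introduce rectangles and state the theorem from which all our results follow. We then prove its geometric half, Proposition \ref{boxtwist}.

\subsection{Definition of the twist and the general theorem.}

\begin{definition}
A \emph{$\delta$-rectangle} for $\cS$ is a quadruple $(a,a',b,b')$ of vectors in $\mathrm{T}^1X$ with the following property. For each $(v,w)\in\{a,a'\}\times\{b,b'\}$ there is a segment in $\cS$, called a \emph{side}, whose initial and terminal vectors are within $\delta$ of $v$ and $w$ respectively, for the metric $d_1$. The \emph{twist} of the rectangle is
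\[ \Delta=d(a,b)+d(a',b')-d(a,b')-d(a',b). \]
\end{definition}

The length of a side differs from the corresponding distance $d(v,w)$ by at most $2\delta$.

\begin{theorem}\label{twist}
For each $\theta\in(0,1]$ there is $\alpha=\alpha(X,\theta)\in(0,1)$ with the following property. Given $\Gamma$, $R>0$ and $\varepsilon\in(0,1)$, there is a constant $C$ such that, if $\cS$ is any $R$-admissible family and
\[ p(T)>\exp(CT^\alpha)\quad\text{for some }T\ge1, \]
then for some $\delta\in[e^{-T},\varepsilon]$ there is a $\delta$-rectangle for $\cS$ satisfying
\begin{itemize}
\item[\textup{(i)}] $\delta^\theta\le|\Delta|\le\varepsilon$;
\item[\textup{(ii)}] $a'\in[\Gamma,\Gamma]a$ and $b'\in[\Gamma,\Gamma]b$;
\item[\textup{(iii)}] $d(a,a')+d(b,b')\le d(a,b)+d(a',b')-1$.
\end{itemize}
\end{theorem}

For this section and the next we fix $\theta$. With $\kappa$ and $D$ as in Lemma \ref{kernel}, we set
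\begin{equation}\label{constants}
k=D+2,\quad m=3k,\quad \lambda=4\kappa mk,\quad P=\lceil3\lambda/\theta\rceil,\quad L=2P+m.
\end{equation}
We will prove the theorem with $\alpha=\log(L-2^{-m})/\log L$.

\subsection{Rectangles in a box: an example.}
The mechanism is easiest to see when all errors are ignored.

\begin{example}
In the hyperboloid model of real hyperbolic $N$-space, $\cosh d(x,y)$ is a bilinear form on $\R^{N+1}$. Suppose that we have points $x_r,y_s$ and positive numbers $u_r,v_s$, for $1\le r,s\le N+3$, with
\[ \cosh d(x_r,y_s)=u_rv_s\quad\text{whenever }r<s. \]
The matrix with entries $u_r^{-1}v_s^{-1}\cosh d(x_r,y_s)-1$ is triangular and has rank at most $N+2$. So one of its diagonal entries is zero, and the product formula must also hold for some pair with $r=s$.
\end{example}

In our application, $x_r$ will start a geodesic that joins a fixed segment, and $y_s$ will end a geodesic that leaves it. For $r<s$ the joining happens before the leaving, and zero twist amounts to the product formula. For $r=s$ the two events happen in the opposite order, and the product formula fails by a definite amount.

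\subsection{Rectangles in a box: the general case.}

\begin{definition}
Let $n\ge1$ be an integer and let $\rho>0$. An \emph{$(n,\rho)$-box} for $\cS$ consists of elements $h_-,h_+$ and $g_i,g_i'$ $(1\le i\le m)$ of $\Gamma$, together with a segment
\[ \sigma_I:[-Pn,(m+P)n]\to X \]
in $\cS$ for each subset $I\subset\{1,\dots,m\}$, satisfying the conditions below. Here $g_i^I$ means $g_i'$ if $i\in I$ and $g_i$ otherwise, and $w_I=g_1^I\cdots g_m^I$.
\begin{itemize}
\item[(B1)] For $0\le l\le m$, the point $\sigma_I(ln)$ is within $R$ of $g_1^I\cdots g_l^Io$.
\item[(B2)] The segment $\sigma_I$ starts within $R$ of $h_-o$ and ends within $R$ of $w_Ih_+o$.
\item[(B3)] $|g_i^{-1}g_i'|\ge\rho$ and $|g_i(g_i')^{-1}|\ge\rho$ for all $i$.
\item[(B4)] $g_i^{-1}g_i'\in[\Gamma,\Gamma]$ for all $i$.
\end{itemize}
\end{definition}

\begin{proposition}\label{boxtwist}
There are $\rho=\rho(X,R)$ and $n_0=n_0(X,R,\theta)$ with the following property. Suppose that $n\ge n_0$ and that an $R$-admissible family $\cS$ has an $(n,\rho)$-box. Put $\delta=e^{-Pn/3}$. Then $\cS$ has a $\delta$-rectangle which satisfies \textup{(ii)} and \textup{(iii)} of Theorem \ref{twist}, and whose twist satisfies
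\[ e^{-\lambda n}\le|\Delta|\le e^{-n/3}. \]
\end{proposition}

The proof occupies the rest of the section. Implied constants depend only on $X$ and $R$, and in particular not on $\rho$. We assume throughout that $n$ is large in terms of $X$, $R$ and $\theta$.

Fix a box and write $\sigma=\sigma_\emptyset$. Put
\[ \pi_l=g_1\cdots g_l,\qquad z_l=\pi_lo,\qquad \gamma_i=\pi_{i-1}g_i'\pi_i^{-1}\quad(1\le i\le m), \]
with $\pi_0=\gamma_0=e$. By (B4), each $\gamma_i$ lies in $[\Gamma,\Gamma]$. Define vectors
\[ a_0=\dot\sigma(-Pn/2),\qquad b_0=\dot\sigma((m+P/2)n),\qquad a_i=\gamma_i^{-1}a_0,\qquad b_j=\gamma_jb_0. \]
Call a pair $(i,j)\in\{0,\dots,m\}^2$ \emph{allowed} if $i=0$, or $j=0$, or $i<j$.

\begin{lemma}\label{sides}
For each allowed pair $(i,j)$ there is a segment $\tau_{ij}\in\cS$ with the following properties.
\begin{enumerate}
\item Its initial and terminal vectors are within $\delta$ of $a_i$ and $b_j$. They occur at the times $-Pn/2+O(1)$ and $(m+P/2)n+O(1)$.
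\item For $0\le l\le m$, the point $\tau_{ij}(ln)$ is within $R$ of
\[ \gamma_i^{-1}z_l\ \text{ if } l<i,\qquad \gamma_jz_l\ \text{ if } l\ge j\ge1,\qquad z_l\ \text{ otherwise.} \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\{i,j\}\setminus\{0\}$. The product $g_1^I\cdots g_l^I$ equals $\pi_l$ if $l<i$, equals $\gamma_i\gamma_j\pi_l$ if $l\ge j\ge1$, and equals $\gamma_i\pi_l$ otherwise. So $\gamma_i^{-1}\sigma_I$ satisfies (2), by (B1). Note also that $w_I=\gamma_i\gamma_j\pi_m$.

By (B1) and (B2), the segments $\sigma_I$ and $\sigma$ are $2R$-close at the times $-Pn$ and $0$. By Lemma \ref{pin}, $\sigma_I$ has a tangent vector within $O(e^{-Pn/2})$ of $a_0$ at a time $-Pn/2+O(1)$. Likewise $\sigma_I$ and $\gamma_i\gamma_j\sigma$ are $2R$-close at the times $mn$ and $(m+P)n$. So $\sigma_I$ has a tangent vector within $O(e^{-Pn/2})$ of $\gamma_i\gamma_jb_0$ at a time $(m+P/2)n+O(1)$. For large $n$ both errors are at most $\delta$. Let $\tau_{ij}$ be the restriction of $\gamma_i^{-1}\sigma_I$ to the interval between these two times.
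\end{proof}

In particular, for an allowed pair and any $t$ in the domain of $\tau_{ij}$,
\begin{equation}\label{times}
\begin{aligned}
d(a_i,\tau_{ij}(t))&=t+Pn/2+O(1),\\
d(\tau_{ij}(t),b_j)&=(m+P/2)n-t+O(1),\\
d(a_i,b_j)&=(m+P)n+O(1).
\end{aligned}
\end{equation}
For all $1\le i,j\le m$, allowed or not, put
\[ \Delta(i,j)=d(a_0,b_0)+d(a_i,b_j)-d(a_0,b_j)-d(a_i,b_0). \]
The next three lemmas estimate these numbers.

\begin{lemma}\label{above}
If $j\ge i+2$, then $(a_0,a_i,b_0,b_j)$ is a $\delta$-rectangle satisfying \textup{(ii)} and \textup{(iii)}, and its twist satisfies $|\Delta(i,j)|\le e^{-n/3}$.
\end{lemma}

\begin{proof}
The segments $\tau_{00},\tau_{i0},\tau_{0j},\tau_{ij}$ serve as sides, and (ii) holds because $\gamma_i,\gamma_j\in[\Gamma,\Gamma]$. All four sides are within $R$ of $z_i$ at time $in$, and within $R$ of $z_{i+1}$ at time $(i+1)n$. By Lemma \ref{pin} they all pass within $O(e^{-n/2})$ of the point $x=\sigma((i+\frac12)n)$. Hence
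\[ d(v,w)=d(v,x)+d(x,w)+O(e^{-n/2}) \]
for each $(v,w)\in\{a_0,a_i\}\times\{b_0,b_j\}$. This gives $\Delta(i,j)=O(e^{-n/2})$.

Applying the triangle inequality at $z_i$ and at $z_{i+1}$, and using \eqref{times}, we get
\[ d(a_0,a_i)\le(2i+P)n+O(1),\qquad d(b_0,b_j)\le(2m+P-2i-2)n+O(1). \]
The sum is at most $2(m+P-1)n+O(1)$. On the other hand $d(a_0,b_0)+d(a_i,b_j)=2(m+P)n+O(1)$, so (iii) holds.
\end{proof}

\begin{lemma}\label{crude}
For all $1\le i,j\le m$ we have $\Delta(i,j)\le3mn$.
\end{lemma}

\begin{proof}
Apply \eqref{times} to the pairs $(0,0)$, $(i,0)$ and $(0,j)$. We find that $\Delta(i,j)=d(a_i,b_j)-(m+P)n+O(1)$, and that
\[ d(a_i,b_j)\le d(a_i,z_m)+d(z_m,z_0)+d(z_0,b_j)=(3m+P)n+O(1). \]
So $\Delta(i,j)\le 2mn+O(1)$.
\end{proof}

\begin{lemma}\label{diagonal}
If $\rho$ is large enough in terms of $X$ and $R$, then $\Delta(i,i-1)\ge1$ for $2\le i\le m$.
\end{lemma}

\begin{proof}
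Put $j=i-1$ and $z=z_j$. The point $y=\tau_{i0}(jn)$ is within $R$ of
\[ \gamma_i^{-1}z=\pi_jg_i(g_i')^{-1}o, \]
so $d(y,z)\ge\rho-R$ by (B3). Applying \eqref{times} to $\tau_{i0}$ and $\tau_{00}$ gives $d(y,b_0)=d(z,b_0)+O(1)$. Let $y'$ be the point of $\tau_{i0}$ nearest to $z$. Since $\tau_{i0}$ ends within $\delta$ of $b_0$,
\[ d(y,y')=|d(y,b_0)-d(y',b_0)|+O(1)\le d(z,y')+O(1). \]
Thus $\rho-R\le d(y,z)\le2d(z,y')+O(1)$. By \eqref{hyp2} we conclude that
\[ (a_i|b_0)_z\ge\rho/2-O(1). \]
In the same way, $\tau_{0j}(jn)$ is within $R$ of $\gamma_jz=\pi_{j-1}g_j'o$, which is at distance $|g_j^{-1}g_j'|\ge\rho$ from $z$. Repeating the argument with distances measured from $a_0$ gives
\[ (a_0|b_j)_z\ge\rho/2-O(1). \]
Since $\sigma$ passes within $R$ of $z$, we have $(a_0|b_0)_z\le R$. Two applications of \eqref{hyp1} give
\[ \min\{(a_0|b_j)_z,\ (b_j|a_i)_z,\ (a_i|b_0)_z\}\le R+2c_0. \]
For large $\rho$ the first and third terms exceed $R+2c_0$, so $(a_i|b_j)_z\le R+2c_0$. Therefore
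\[ \Delta(i,j)=2\bigl[(a_0|b_j)_z+(a_i|b_0)_z-(a_0|b_0)_z-(a_i|b_j)_z\bigr]\ge2\rho-O(1), \]
which is at least $1$ when $\rho$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boxtwist}]
Fix $\rho$ as in Lemma \ref{diagonal}. By Lemma \ref{above}, it is enough to find $i$ and $j\ge i+2$ with $|\Delta(i,j)|\ge e^{-\lambda n}$. Suppose that there are none.

For $1\le r,s\le k$, put $i=3r$ and $j=3s-1$, and define
\[ A_{rs}=\Psi(a_i,b_j)\,e^{\kappa[d(a_0,b_0)-d(a_0,b_j)-d(a_i,b_0)]}-1. \]
The matrix $A$ is obtained from $(\Psi(a_i,b_j))$ by rescaling rows and columns and subtracting a matrix of rank one. Its rank is therefore at most $D+1<k$, so $\det A=0$. Lemma \ref{kernel} gives
\[ e^{\kappa\Delta(i,j)}\le A_{rs}+1\le e^{\kappa\Delta(i,j)}\bigl(1+De^{-2d(a_i,b_j)}\bigr). \]
We draw three conclusions.
\begin{itemize}
\item If $r=s$, then $j=i-1$, and $A_{rr}\ge e^\kappa-1\ge1$ by Lemma \ref{diagonal}.
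\item For all $r,s$, Lemma \ref{crude} gives $|A_{rs}|\le(D+1)e^{3\kappa mn}\le e^{4\kappa mn}$.
\item If $r<s$, then $j\ge i+2$. So $|\Delta(i,j)|<e^{-\lambda n}$, while $d(a_i,b_j)\ge Pn\ge\lambda n$ by \eqref{times}. Hence $A_{rs}=O(e^{-\lambda n})$.
\end{itemize}
Apart from the product of the diagonal entries, every term in the expansion of $\det A$ contains an entry with $r<s$. Since $\det A=0$ and $\lambda=4\kappa mk$, we obtain
\[ 1\le\prod_rA_{rr}=O\bigl(k!\,e^{-\lambda n}e^{4\kappa m(k-1)n}\bigr)=O\bigl(k!\,e^{-4\kappa mn}\bigr). \]
This is false for large $n$.
\end{proof}

\section{Existence of boxes and the complexity bound}\label{sec4}

It remains to show that a family without boxes has small complexity. We keep the constants \eqref{constants}, and we fix $\rho$ as in Proposition \ref{boxtwist}.

\subsection{Boxes in dense sets of words.}
The following lemma is a weak form of a theorem of Erd\H os \cite{Erd}. We include the usual proof.

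\begin{lemma}\label{erdos}
Let $U$ be a set with $N$ elements, and let $W\subset U^m$ satisfy $\#W>2N^{m-2^{-m}}$. Then there are $g_i\ne g_i'$ in $U$ such that $\{g_1,g_1'\}\times\dots\times\{g_m,g_m'\}\subset W$.
\end{lemma}

\begin{proof}
Choose all the $g_i,g_i'$ independently and uniformly from $U$. Let $q_l$ be the probability that
\[ \{g_1,g_1'\}\times\dots\times\{g_l,g_l'\}\times\{g_{l+1}\}\times\dots\times\{g_m\}\subset W. \]
Then $q_0=\#W/N^m$. Conditioning on all variables other than $g_l,g_l'$ and applying Cauchy--Schwarz gives $q_l\ge q_{l-1}^2$. Hence $q_m>2^{2^m}/N\ge m/N$. The probability that $g_i=g_i'$ for some $i$ is at most $m/N$, so the required elements exist.
\end{proof}

\begin{proposition}\label{recursion}
There is $C_1=C_1(\Gamma,R,\theta)$ such that, if an $R$-admissible family has no $(n,\rho)$-box, then
\[ p(Ln)\le (2n)^{C_1}\,p(n)^{L-2^{-m}}. \]
\end{proposition}

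\begin{proof}
Join distinct elements $g,g'\in\Gamma$ by an edge if $|g^{-1}g'|<\rho$ or $|g(g')^{-1}|<\rho$. This graph has degree less than $2V(\rho)$, so it has a proper colouring with $2V(\rho)$ colours. Define the \emph{type} of $g$ to be its colour together with its image in $\Gamma/[\Gamma,\Gamma]$. Any two distinct elements of the same type satisfy the conditions in (B3) and (B4). Since $E(n)\subset E(1)^n$, the number of types occurring in $E(n)$ is at most
\[ t_n=2V(\rho)(n+1)^{V(1+2R)}. \]

We may assume that $E(Ln)$ is not empty. For each $\gamma\in E(Ln)$, choose a segment $\sigma:[-Pn,(m+P)n]\to X$ in $\cS$ which starts within $R$ of $o$ and ends within $R$ of $\gamma o$. Choosing points of $\Gamma o$ within $R$ of $\sigma(0),\sigma(n),\dots,\sigma(mn)$ gives a factorization
\[ \gamma=hg_1\cdots g_mh_+,\qquad h,h_+\in E(Pn),\quad g_i\in E(n), \]
in which $\sigma(ln)$ is within $R$ of $hg_1\cdots g_lo$ for $0\le l\le m$.

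By \eqref{submult} we have $p(Pn)\le p(n)^P$. So at least $p(Ln)\,p(n)^{-2P}t_n^{-m}$ elements $\gamma$ share the same $h$, the same $h_+$, and the same sequence of types of $g_1,\dots,g_m$. These elements give distinct tuples $(g_1,\dots,g_m)\in E(n)^m$. If there were more than $2p(n)^{m-2^{-m}}$ of them, Lemma \ref{erdos} would give an $(n,\rho)$-box, with $h_-=h^{-1}$ and with the corresponding translates $h^{-1}\sigma$ as the segments $\sigma_I$. Hence
\[ p(Ln)\le2t_n^m\,p(n)^{2P+m-2^{-m}}, \]
which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Take an integer $n_0$ as in Proposition \ref{boxtwist}, large enough that $e^{-n_0/3}\le\varepsilon$. Fix $T\ge1$, and suppose that $\cS$ has no rectangle of the kind described in the theorem. We will bound $p(T)$. The constants $C_2,C_3,C_4$ below do not depend on $\cS$ or $T$.

Suppose that $n\ge n_0$ and $Ln\le T$. Then $\delta=e^{-Pn/3}$ lies in $[e^{-T},\varepsilon]$, and $\delta^\theta\le e^{-\lambda n}$ by the choice of $P$. So Proposition \ref{boxtwist} shows that there is no $(n,\rho)$-box, and Proposition \ref{recursion} applies.

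Write $F_j=\log p(L^jn_0)$, and note that $L-2^{-m}=L^\alpha>1$. We have
\[ F_0\le\log V(n_0+2R),\qquad F_{j+1}\le L^\alpha F_j+C_2(j+1)\quad\text{if }L^{j+1}n_0\le T. \]
Dividing by $L^{\alpha(j+1)}$ and summing, we get $F_j\le C_3L^{\alpha j}$ whenever $L^jn_0\le T$. Now write
\[ T=r+\sum_{j:\,L^jn_0\le T}c_jL^jn_0 \]
with $0\le r<n_0$ and integers $0\le c_j<L$. By \eqref{submult},
\[ \log p(T)\le\log V(n_0+2R)+LC_3\sum_{j:\,L^j\le T}L^{\alpha j}\le C_4T^\alpha. \]
The theorem follows with $C=C_4$.
\end{proof}

\subsection{Minimizing geodesics.}\label{ssmain}
We now return to the assumptions of the introduction. Let $\cC\subset X$ be the convex hull of the limit set, and choose $R$ so that every point of $\cC$ is within $R$ of $\Gamma o$. Except in the proof of Theorem \ref{eigen}, we apply Theorem \ref{twist} with
\[ \theta=\tfrac12,\qquad\varepsilon=2^{-10},\qquad\alpha=\alpha(X,\tfrac12). \]
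Any rectangle that it provides then satisfies
\begin{equation}\label{big}
|\Delta|\ge\delta^{1/2}\ge32\delta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cS$ be the family of segments in $\cC$ whose projections to $\Mab$ realize the distance between their end points. It is $R$-admissible, because $\Gamma$ acts on $\Mab$ by isometries.

Consider a $\delta$-rectangle for $\cS$ which satisfies (ii). The vectors $a$ and $a'$ lie over a single point $\bar a\in\Mab$, and $b$ and $b'$ lie over a single point $\bar b$. The length of each side is therefore within $2\delta$ of $d(\bar a,\bar b)$. So each of the four distances in the definition of $\Delta$ is within $4\delta$ of $d(\bar a,\bar b)$, and $|\Delta|\le16\delta$. This is incompatible with \eqref{big}. By Theorem \ref{twist},
\[ p(T)\le\exp(CT^\alpha)\quad\text{for all }T\ge1. \]
Part (2) now follows from Lemma \ref{small}.

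For part (1), take a closed geodesic of length $\ell\le T$ which is shortest in its homology class. It lifts to a segment $\sigma:[0,\ell]\to\cC$ with $d(\sigma(0),o)\le R$ and $\sigma(\ell)=\gamma\sigma(0)$, and $\gamma\in\Gamma$ determines the closed geodesic. Any shorter path in $\Mab$ between the images of $\sigma(0)$ and $\sigma(\ell)$ would project to a shorter closed curve in the same homology class. Hence $\sigma\in\cS$, and
\[ \gamma\in E(\ell)\subset E(\lfloor\ell\rfloor)\cdot\{g\in\Gamma:|g|\le1+2R\}. \]
The number of such $\gamma$ is at most $V(1+2R)\sum_{0\le n\le T}p(n)$. This is bounded by $\exp(CT^\alpha)$ after increasing $C$.
\end{proof}

\section{Consequences of the complexity bound}\label{sec5}

We deduce the remaining statements from the introduction, and then give two examples which show the limits of the method.

\subsection{Mather measures and nearly optimal geodesics.}
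We use the following standard calibration from Aubry--Mather theory. For a closed $1$-form $\omega$, write $\omega(\gamma)$ for its period on $\gamma\in\Gamma$.

\begin{lemma}\label{calibration}
If $\omega$ is not exact, then $c(\omega)>0$, and there is a $c(\omega)$-Lipschitz function $u:X\to\R$ with $u(\gamma x)=u(x)+\omega(\gamma)$ for all $\gamma\in\Gamma$ and $x\in X$.
\end{lemma}

\begin{proof}
Write $c=c(\omega)$. Each $\gamma\ne e$ determines a closed geodesic, of length $\ell(\gamma)\le|\gamma|$, which carries an invariant probability measure. So $\omega(\gamma)\le c\,\ell(\gamma)$. Since some period is positive, we get $c>0$ and $\omega(\gamma)\le c|\gamma|$.

Let $F$ be a primitive of the lift of $\omega$ to $X$. As $\Gamma$ acts cocompactly on $\cC$, the quantity $F(y)-F(x)-c\,d(x,y)$ is bounded above for $x,y\in\cC$. Hence
\[ u(x)=\sup_{y\in\cC}\bigl(F(y)-c\,d(x,y)\bigr) \]
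is finite. It is $c$-Lipschitz and transforms under $\Gamma$ as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mather}]
Let $\mu$ be a Mather measure of $\omega$, and let $u$, $F$ and $c$ be as above. By Poincar\'e recurrence, $\mu$ is supported on $\Omega$. For $t\ge0$, the function $v\mapsto u(v(t))-u(v(0))$ descends to $\mathrm{T}^1M$ and is at most $ct$. Since $u-F$ descends to a continuous function on $M$, and $\mu$ is invariant, its integral is $t\int\omega\,d\mu=ct$. So it equals $ct$ on the support of $\mu$.

The function $u$ descends to a $c$-Lipschitz function on $\Mab$. A geodesic along which it increases at rate $c$ is therefore minimizing in $\Mab$. Thus $\mu$ is supported on $Z_{\min}$, and it has zero entropy by Theorem \ref{main} and the variational principle.

A boundary point of $\mathcal B$ maximizes some nonzero class $[\omega]$ over $\mathcal B$. Every measure with that rotation vector is a Mather measure of $\omega$, which gives the second statement.
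\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Scale $\omega$ so that $c(\omega)=1$, and take $u$ from Lemma \ref{calibration}. After increasing $C$ we may assume that $\eta\le3^{-4}$. Put
\[ \beta=\eta^{1/2},\qquad N=\lfloor\tfrac12\log(1/\eta)\rfloor\ge2. \]
Define the \emph{defect} of a segment to be its length minus the increase of $u$ along it. The defect is nonnegative and additive. So the segments in $\cC$ with defect at most $\beta$ form an $R$-admissible family $\cS$.

In a $\delta$-rectangle for $\cS$, each of the four distances satisfies
\[ u(w)-u(v)\le d(v,w)\le u(w)-u(v)+\beta+4\delta. \]
Hence $|\Delta|\le2\beta+8\delta$. If \eqref{big} holds as well, then $8\delta\le\frac14\delta^{1/2}$, and so $\delta^{1/2}<3\beta$. This is impossible for $\delta\ge e^{-N}$, because $e^{-N/2}\ge\eta^{1/4}\ge3\beta$. Theorem \ref{twist} therefore gives $p(N)\le\exp(CN^\alpha)$, with $C$ independent of $\omega$ and $\eta$.

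A closed geodesic counted by $N_\eta(T)$ lifts to a segment of defect at most $\eta T$, which starts within $R$ of $o$ and ends within $R$ of $\gamma o$. Here $\gamma$ is the corresponding deck transformation. Cut the segment into at most $T/N$ pieces of length $N$ and one shorter piece. At most $\eta T/\beta=\beta T$ of the pieces have defect greater than $\beta$. Thus $\gamma$ is a product of at most $T/N+1$ factors $g$ with $|g|\le N+2R$, and all but at most $\beta T+1$ of them lie in $E(N)$. Counting the choices for the number of factors, the exceptional positions, and the factors themselves, we get
\[ N_\eta(T)\le(T+1)\,2^{T/N}\,p(N)^{T/N}\,V(N+2R)^{\beta T+1}. \]
Since $\beta\le e^{-N}$ and $\log V(N+2R)=O(N)$, the exponential growth rate of the right side is $O(N^{\alpha-1})$. Finally $N\ge\frac14\log(1/\eta)$, and the theorem follows.
\end{proof}

\subsection{Lipschitz maps to trees.}
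Here condition (iii) takes the place of condition (ii).

\begin{proof}[Proof of Theorem \ref{trees}]
Rescale $Y$ so that $c=1$. Let $\cS$ be the $R$-admissible family of segments in $\cC$ on which $f$ is an isometry. Consider a $\delta$-rectangle for $\cS$ which satisfies (iii), with $\delta\le2^{-10}$. For each $(v,w)\in\{a,a'\}\times\{b,b'\}$ we have
\[ d(v,w)-4\delta\le d_Y(fv,fw)\le d(v,w). \]
Set
\begin{align*}
S_1&=d_Y(fa,fb)+d_Y(fa',fb'),\\
S_2&=d_Y(fa,fb')+d_Y(fa',fb),\\
S_3&=d_Y(fa,fa')+d_Y(fb,fb').
\end{align*}
In a real tree the largest of these three sums is attained at least twice. By (iii) we have $S_3\le S_1+8\delta-1<S_1$. So $S_1=S_2$, and $|\Delta|\le8\delta$. This is incompatible with \eqref{big}. Theorem \ref{twist} gives $p(T)\le\exp(CT^\alpha)$, and Lemma \ref{small} applies to $Z_f$.
\end{proof}

\subsection{H\"older eigenfunctions.}
The freedom to choose $\theta$ lets us handle any H\"older exponent.

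\begin{proof}[Proof of Theorem \ref{eigen}]
Suppose that $\zeta\ne0$, and let $\nu\in(0,1]$ be a H\"older exponent for $\chi$. Lift $\chi$ to the pre-image of $Z$ in $\mathrm{T}^1X$, and let $\cS$ be the family of lifts of orbit segments in $Z$. Since $Z$ has positive entropy, Lemma \ref{small} shows that $p(T)$ satisfies no bound $\exp(CT^{\alpha'})$ with $\alpha'<1$. Apply Theorem \ref{twist} with $\theta=\nu/2$. For every $\varepsilon\in(0,1)$ we get a $\delta$-rectangle with $\delta\le\varepsilon$ and
\[ \delta^{\nu/2}\le|\Delta|\le\varepsilon. \]

Let $\ell_{vw}$ be the length of the side from $v$ to $w$. Then $e^{i\zeta\ell_{vw}}$ is the ratio of the values of $\chi$ at the terminal and initial vectors of that side. At each corner of the rectangle, the two sides meeting there have vectors within $2\delta$ of each other. Consequently
\[ e^{i\zeta(\ell_{ab}+\ell_{a'b'}-\ell_{ab'}-\ell_{a'b})}=1+O(\delta^\nu), \]
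where the implied constants now depend on $\chi$ and $\zeta$ but not on $\varepsilon$. The alternating sum of lengths is within $8\delta$ of $\Delta$, so $|e^{i\zeta\Delta}-1|=O(\delta^\nu)$. If $|\zeta|\varepsilon\le1$, the left side is at least $|\zeta\Delta|/2$. Hence $\delta^{\nu/2}=O(\delta^\nu)$, which is false for small $\varepsilon$.
\end{proof}

\subsection{Examples with positive entropy.}\label{sslimits}
Hyperbolicity alone does not imply Theorem \ref{main}. In a bouquet of two circles of length one, every positive word in the generators is shortest in its homology class, and there are exponentially many such words. The universal cover is a $\mathrm{CAT}(-1)$ space; what fails is Lemma \ref{kernel}.

Theorem \ref{twist} holds for arbitrary discrete groups. So the proof of Theorem \ref{main} shows that, in any rank one quotient, a compact invariant set of geodesics which minimize in $\Mab$ has zero entropy. This statement is false in rank two.

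\begin{example}
Let $X=\mathbb H^2\times\mathbb H^2$, with coordinates $z_j=x_j+iy_j$. Write $\bar s$ for the Galois conjugate of $s\in\Z[\sqrt2]$, and let $\vartheta=3+2\sqrt2$. The maps
\[ (z_1,z_2)\mapsto(z_1+s,z_2+\bar s)\quad(s\in\Z[\sqrt2]),\qquad (z_1,z_2)\mapsto(\vartheta z_1,\vartheta^{-1}z_2) \]
generate a discrete torsion free group $\Gamma$. The function $u=(\log y_1-\log y_2)/\sqrt2$ has gradient of length one, and each element of $\Gamma$ changes it by a constant. Its gradient lines are therefore geodesics which minimize in $\Mab$. Those lying in $\{y_1y_2=1\}$ form a compact invariant set in $\mathrm{T}^1(\Gamma\backslash X)$. The flow on this set is a constant time suspension of a hyperbolic automorphism of the $2$-torus, so it has positive entropy.
\end{example}

\end{document}
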